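\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\bk}{{\bar k}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\title{Anderson Localization for the Fractional Laplacian with a Bernoulli Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the fractional Schr\"odinger operator $\Ds+\sum_j\omega_j\varphi(\cdot-j)$ on $\R^n$ with independent Bernoulli couplings. For all $n\ge1$ and all $s\in(0,1)$ we prove pure point spectrum and dynamical localization near the bottom of the spectrum. This is the fractional counterpart of the theorem of Bourgain and Kenig from which the quantitative Landis problem arose. Their scheme does not apply, because the kernel $|x|^{-n-2s}$ is barely integrable. We replace it by two estimates. The first is a Landis-type lower bound with an arbitrarily small exponent, which holds with high probability. The second is a Wegner estimate on polynomial scales, in which a state is measured by its far field.
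\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the random operator
\begin{equation}\label{eq:H}
H_\omega=\Ds+V_\omega\quad\text{on }L^2(\R^n),\qquad V_\omega=\sum_{j\in\Z^n}\omega_j\varphi(\cdot-j),
\end{equation}
where $n\geq1$ and $s\in(0,1)$. The $\omega_j\in\{0,1\}$ are independent, identically distributed and not constant. The measurable function $\varphi$ satisfies $0\le\varphi\le1$, vanishes outside $Q_0=[-\frac12,\frac12)^n$, and is bounded below by a positive constant on some ball. The spectrum is almost surely $[0,\infty)$, and we ask whether it is pure point near $0$.

For $s=1$ this was proved by Bourgain and Kenig \cite{BK}, and extended to general laws by Germinet and Klein \cite{GK}. A Bernoulli variable allows no spectral averaging, so one has to know that changing a distant coupling moves an eigenvalue. For this purpose Bourgain and Kenig proved the lower bound $\exp(-CR^{4/3}\log R)$ for solutions at distance $R$, a quantitative answer to the question of Landis. The lattice problem was solved in \cite{DS} for $n=2$, in \cite{LZ} for $n=3$, and recently in \cite{LLZ} for all $n\ge2$.

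R\"uland and Wang \cite{RW} obtained the fractional analogue of the Bourgain--Kenig lower bound, with exponent $4s/(4s-1)$ for $s>1/4$. The analogue of the localization theorem has remained open. On the lattice, hopping with power decay is covered by the method of Aizenman and Molchanov \cite{AM} if the law of $\omega_j$ is sufficiently continuous. For Bernoulli potentials, Liu, Shi and Zhang \cite{LSZ} treat one-dimensional hopping with a rational symbol, which decays exponentially. We know of no earlier proof of localization for a Bernoulli potential and hopping with power decay, even for $n=1$.

\subsection{Localization}

Our main result holds in every dimension and for every fractional power.

\begin{thm}\label{thm:loc}
Let $n\ge1$ and $s\in(0,1)$. There are $E_0,c,C>0$ such that, almost surely, the spectrum of $H_\omega$ in $I=[0,E_0)$ is pure point. Moreover,
\[
\EE\,\sup_{t\in\R}\big\|1_{\{|x|>r\}}\,e^{-itH_\omega}1_I(H_\omega)\,1_{Q_0}\big\|\le Cr^{-c}\qquad\text{for all }r\ge1 .
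\]
\end{thm}

We make no attempt to optimize $c$. Exponential localization is impossible here. If an eigenfunction $u$ decayed exponentially, then $\hat u$ and $|\xi|^{2s}\hat u$ would both be real analytic, which forces $u=0$ (compare \cite{KW} for $s=1/2$).

The obstacle to Theorem \ref{thm:loc} is not the value of the Landis exponent. Two wells at distance $L$ interact with strength $L^{-n-2s}$, and the second well has $L^n$ possible positions. One therefore needs an almost Lipschitz Wegner estimate on polynomially small energy intervals. The method of \cite{BK} controls only exponentially small ones.

\subsection{Quantitative estimates}

Our Wegner estimate, Proposition \ref{prop:wegner}, uses the polynomial tail of a state. It says nothing about states whose tails are abnormally small. These are excluded by the following Landis-type theorem. A \emph{random periodic configuration} has an even period $\cL$ in each coordinate and independent entries, with the given law, in one period.

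\begin{thm}\label{thm:landis}
Let $n\geq1$, $s\in(0,1)$ and $\nu_0>0$. There is $E_0>0$ with the following property. Let $P>0$ and $|E|\le E_0$, and let $\omega$ be a random periodic configuration of period $\cL\ge\cL_0(P)$. With probability at least $1-\cL^{-P}$, every real periodic $u$ with $\|u\|_{L^\infty}=1$ and $\|(H_\omega-E)u\|_{L^\infty}\le\exp(-\cL^{\nu_0})$ satisfies
\[
\inf_{x\in\R^n}\|u\|_{L^2(B(x,1))}\ge\exp(-\cL^{\nu_0}).
\]
\end{thm}

The two estimates are proved together by induction on scales. The Wegner estimate rests on three facts. A resonance that is visible on one scale has a much larger far field on a smaller scale. At most sites the solution has the phase of its far field, so the resonant configurations form an antichain. Finally, a weaker resonance survives when these sites are resampled, so the gain from Sperner's lemma can be iterated with almost no loss.

Several ideas are borrowed. The induction on scales goes back to \cite{FS}. Free sites, Sperner's lemma and the counting of bad boxes at all energies come from \cite{BK}. Probabilistic unique continuation appears in \cite{DS,LLZ}, and the choice of a spectral gap in Lemma \ref{lem:sperner} is inspired by \cite{DS}. Imbrie \cite{Im} accumulates gains over scales for discrete disorder, and Chulaevsky \cite{Ch} uses power tails of $\varphi$ to smooth the disorder. Section \ref{sec:carl} follows the Mellin transform method of \cite{JK}.

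\subsection{Organization of the article}

Section \ref{sec:aux} sets up the induction. Section \ref{sec:carl} contains a Carleman inequality and the resulting propagation of smallness. Sections \ref{sec:lower} and \ref{sec:wegner} prove the lower bound and the Wegner estimate on one scale. Theorems \ref{thm:loc} and \ref{thm:landis} are deduced in Section \ref{sec:proofs}.

\section{Auxiliary Results}\label{sec:aux}

\subsection{Splitting off the far field}

We write $p=n+2s$ and $\varphi_j=\varphi(\cdot-j)$, and call $Q_j=j+Q_0$ a \emph{cell}. For periodic objects, distances are taken modulo the period and $\|\cdot\|_2$ is the norm on one period. We use the norms
\[
\|u\|_{x,r}=\sup_{y\in\R^n}e^{-\sqrt{|y-x|/r}}\,|u(y)| .
\]
They increase with $r$ and satisfy $\|u\|_{y,r}\le e^{\sqrt{|x-y|/r}}\|u\|_{x,r}$. A function is \emph{$\ell$-smooth} if its Fourier transform is supported in $\{|\xi|\le1/\ell\}$.

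Fix a radial function $0\le\chi\le1$ of Gevrey class $5/4$, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$. Put
\[
\Gamma_\ell=\chi(\ell D),\qquad K_\ell=-|D|^{2s}\chi(2\ell D),\qquad T_\ell=\Ds+K_\ell .
\]
The equation $H_\omega u=Eu$ then reads $(T_\ell+V_\omega-E)u=K_\ell u$. The operator $T_\ell$ has range about $\ell$, and $K_\ell u=K_\ell\Gamma_\ell u$ is the \emph{far field} of $u$.

\begin{lem}\label{lem:kernels}
Let $\ell$ be large and $\ell\le\ell'\le r$.
\begin{itemize}
\item[(a)] The kernels satisfy $|\Gamma_\ell(x)|\le C\ell^{-n}e^{-(|x|/\ell)^{2/3}}$ and $|K_\ell(x)|\le C(\ell+|x|)^{-p}$. For $|x|\ge\ell$ we have $|K_\ell(x)-c_{n,s}|x|^{-p}|\le C\ell^{-p}e^{-(|x|/\ell)^{2/3}}$, where $c_{n,s}>0$.
\item[(b)] In the norm $\|\cdot\|_{x,r}$, the operators $\Gamma_\ell$ and $\ell^{2s}(K_\ell-K_{\ell'})$ are bounded by $C$. So is $\ell\nabla$ on $\ell$-smooth functions.
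\item[(c)] $S_\ell=(T_\ell+1)^{-1}$ is convolution with a measure of integral $1$, and $\int e^{\sqrt{|y|/\ell}}\,d|S_\ell|\le1+C\ell^{-s/2}$.
\item[(d)] $\|u\|_{C^s(Q_j)}\le C(\|u\|_{j,\ell}+\|T_\ell u\|_{j,\ell})$. If $u$ is periodic and $(T_\ell+B)u=h$, where $B$ is bounded on all $L^q$, then $\|u\|_\infty\le C_B(\|u\|_2+\|h\|_\infty)$.
\end{itemize}
\end{lem}

\begin{proof}
The symbol of $T_1$ is a sum of dyadic rescalings of one Gevrey function, so its kernel is $O(e^{-|x|^{2/3}})$ for $|x|\geq1$. This gives (a), and (b) follows.

For (c), let $\tilde T$ be $\Ds$ with the jumps longer than $\ell$ removed. Then $(\tilde T+1)^{-1}$ is convolution with the law of a random vector $X$, and $\EE\cosh(X_i/\ell)\le1+C\ell^{-2s}$. Hence $\EE e^{\sqrt{|X|/\ell}}\le1+C\ell^{-s/2}$. By (a), $T_\ell-\tilde T$ is convolution with a measure of weighted mass $O(\ell^{-2s})$, and we sum a Neumann series.

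Part (d) is the usual interior regularity for $\Ds$, see \cite{Si}, combined with (a).
\end{proof}

By (b) we can fix $c_0\in(0,10^{-3}/n)$ such that, for $\ell$-smooth $v$,
\begin{equation}\label{eq:bern}
|v(x')-v(x)|\le10^{-3}\|v\|_{x,\ell}\qquad\text{if }|x'-x|\le\sqrt n\,c_0\ell .
\end{equation}

\subsection{Good points}

Put $\delta=s/(20p)$ and $\beta=\delta/(10p)$. Choose $\gamma,\epsilon,\kappa,\nu>0$ in this order, each sufficiently small in terms of $n$, $s$ and its predecessors. Then choose $\ell_0$ large, and set
\[
\ell_{k+1}=\ell_k^{1+\epsilon},\qquad b_k=\ell_k^{1+\kappa},\qquad m_k=\ell_k^{\nu},\qquad\eta_k=\ell_k^{\gamma-2s+n\kappa}.
\]
We write $T_k,K_k,\Gamma_k$ for the operators on scale $\ell_k$, and
\[
\cN_ku=|\Gamma_ku|+e^{-m_k}|u|,\qquad A_k=(\Gamma_k^2+e^{-m_k})^{1/2}.
\]
All energies satisfy $|E|\le(\log\ell_0)^{-2p-2}$.

\begin{defi}\label{def:good}
Let $U$ be a bounded linear operator on $L^\infty(\R^n)$. A point $x$ is \emph{$k$-good for $U$} if
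\begin{equation}\label{eq:good}
\cN_ku(x)\le\ell_k^{2s-\gamma}\|f\|_{x,b_k}+e^{2m_k}\|g\|_{x,b_k}+e^{-2m_k}\|u\|_{x,b_k}
\end{equation}
whenever $u,f,g\in L^\infty$ and $(T_k+U)u=\Gamma_kf+g$.

Let $\omega\in[0,1]^{\Z^n}$ and $E$ be given. We call $x$ \emph{$k$-good} if it is $k$-good for every $U$ that acts on each cell separately, has norm at most $10$, and satisfies
\[
\|(U-V_\omega+E)v\|_{L^\infty(Q_j)}\le e^{-5m_k}\|v\|_{C^s(Q_j)}
\]
on the cells that meet $B(x,b_k)$. Otherwise $x$ is \emph{$k$-bad}.
\end{defi}

Goodness depends only on the couplings of these cells. On these cells, Lemma \ref{lem:kernels}(d) gives
\begin{equation}\label{eq:tol}
|(U-V_\omega+E)u|\le Ce^{-5m_k}\big(\|u\|_{x,b_k}+\|f\|_{x,b_k}+\|g\|_{x,b_k}\big).
\end{equation}

\begin{lem}\label{lem:iter}
Suppose that all points of $B(x,d)$ are $k$-good for $U$, and put $r=\ell_{k+1}$. Let $u,F,g$ be bounded, with $F$ being $r$-smooth, and let $(T_{k+1}+U-\theta\Gamma_{k+1}^2)u=F+g$ with $|\theta|\le\eta_{k+1}$. Then
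\[
\|\cN_ku\|_{x,r}\le2\ell_k^{2s-\gamma}\|F\|_{x,r}+2e^{2m_k}\|g\|_{x,r}+Ce^{-\frac12\sqrt{d/r}}\|u\|_{x,4r}.
\]
In particular, if all points of $B(x,b_{k+1}/2)$ are $k$-good, then $x$ is $(k+1)$-good. This holds in both senses of Definition \ref{def:good}.
\end{lem}

\begin{proof}
We have $(T_k+U)u=\Gamma_kf+g$ with $f=F+(K_k-K_{k+1}+\theta\Gamma^2_{k+1})\Gamma_ku$. Apply \eqref{eq:good} at $y\in B(x,d)$ and multiply by $e^{-\sqrt{|y-x|/r}}$. Since $r\ge b_k$, the result is at most
\[
\ell_k^{2s-\gamma}\|F\|_{x,r}+e^{2m_k}\|g\|_{x,r}+C\big(\ell_k^{-\gamma}+\ell_k^{2s-\gamma}\eta_{k+1}+e^{-m_k}\big)\|\cN_ku\|_{x,r}.
\]
The last coefficient is less than $1/2$. The points outside $B(x,d)$ produce the error term. The second claim follows from $\cN_{k+1}u(x)\le C\|\cN_ku\|_{x,r}$.
\end{proof}

The statement that we prove by induction is
\begin{equation}\tag{$P_k$}
\PP\big(B(x,b_k)\text{ contains a $k$-bad point}\big)\le\ell_k^{-\gamma}\qquad\text{for all }x.
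\end{equation}

\begin{lem}\label{lem:init}
Let $a=\log^2\ell_k$, $|E|\le a^{-p-1}$ and $\omega\in[0,1]^{\Z^n}$. Suppose that each point of $B(x,b_k)$ is within distance $a$ of a site with $\omega_j=1$. Let $V^0$ be obtained from $V_\omega$ by putting $\omega_j=1$ in the cells that miss $B(x,b_k)$. Then $G^0=(T_k+V^0-E)^{-1}$ satisfies
\[
\|G^0h\|_{x,\ell_k}\le Ca^p\|h\|_{x,\ell_k},\qquad\tfrac12\le G^01\le Ca^p ,
\]
and $x$ is $k$-good. In particular $(P_k)$ holds for these energies.
\end{lem}

\begin{proof}
Let $H^0=\Ds+V^0$. The lower bound for the stable heat kernel gives
\[
1-e^{-H^0}1=\int_0^1e^{-tH^0}V^0\,dt\ge e^{-1}\int_0^1e^{-t\Ds}V^0\,dt\ge ca^{-p}.
\]
Thus $(H^0-E)^{-1}$ preserves positivity and has norm at most $Ca^p$ on $L^\infty$. Also $(H^0-E)^{-1}1\ge(1+|E|)^{-1}$. Adding $K_k$ changes the inverse by $O(a^{2p}\ell_k^{-2s})$.

Write $G^0=(1-S(1-V^0+E))^{-1}S$ with $S=S_{\ell_k}$. The first factor has norm at most $Ca^p$. By Lemma \ref{lem:kernels}(c), conjugation by the weight, or by a truncation of it, changes $S$ by $O(\ell_k^{-s/2})$. This proves the weighted bound. Now \eqref{eq:good} follows from $u=G^0(\Gamma_kf+g+(V^0-E-U)u)$ and \eqref{eq:tol}. The hypothesis on $\omega$ fails near a given ball with probability at most $Cb_k^ne^{-ca}$.
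\end{proof}

A periodic configuration is \emph{$J$-sparse at level $i$} if, in each ball of radius $\ell_{i+3}$, the $i$-bad points can be covered by $J$ balls of radius $10b_i$. Distant points are bad independently. Hence $(P_i)$ implies, for periods $\cL\geq\ell_{i+1}$,
\begin{equation}\label{eq:sparse}
\PP(\omega\text{ is not $J$-sparse at level }i)\le C\cL^n(C\ell_i^{4n\epsilon-\gamma})^J\le C\cL^n\ell_i^{-\gamma J/2}.
\end{equation}

\subsection{Regular sites}

A site $j\in2\Z^n$ is \emph{$k$-regular} if two conditions hold. First, each point of $B(j,3b_1)$ is within distance $\log^2\ell_0$ of a site $j'\notin2\Z^n$ with $\omega_{j'}=1$. Second, for $0\le i\le k$, all points of $B(j,2b_{i+1})$ are $i$-good.

\begin{lem}\label{lem:free}
\emph{(a)} Replace the couplings at some $k$-regular sites by arbitrary numbers in $[0,1]$. Then the sets of $i$-good points, $i\le k$, and the set of $k$-regular sites do not change.

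\emph{(b)} Assume $(P_i)$ for $i\le k-2$, with $k$ large. With probability at least $1-\exp(-\ell_k^{\epsilon/4})$, a given ball of radius $c_0\ell_k$ contains at least $c\ell_k^n$ sites that are $(k-2)$-regular.
\end{lem}

\begin{proof}
(a) Only points within $b_i+\sqrt n$ of a modified site can be affected at level $i$. They are good both before and after the change. For $i=0$ this is Lemma \ref{lem:init}, and for $i\ge1$ it follows by induction from Lemma \ref{lem:iter}.

(b) A site of $2\Z^n$ fails to be regular with probability at most $C\sum_i\ell_i^{2n\epsilon-\gamma}\le1/2$. These events are independent at distance $10b_{k-1}$. Split the sites into sublattices of this mesh and use Hoeffding's inequality.
\end{proof}

Suppose that a set $\cR$ is selected from the set of $k$-regular sites by a deterministic rule. By (a), the configurations are partitioned into \emph{fibres} $\{0,1\}^{\cR}$. Conditionally on a fibre, the couplings in $\cR$ are independent and have their original law.

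At a regular site a solution is, up to a small error, a positive multiple of its far field.

\begin{lem}\label{lem:profile}
Let $k$ be large, let $j$ be $(k-1)$-regular, and let $|z-E|\le e^{-5m_k}$. Suppose that $(T_k+V_\omega-z)u=F+g$, where $u,F,g$ are bounded and $F$ is $\ell_k$-smooth. Put
\[
M=\|F\|_{j,\ell_k}+e^{3m_k}\|g\|_{j,\ell_k}+\exp(-\ell_k^{\kappa/3})\|u\|_\infty .
\]
Then $|u-F(j)w|\le\ell_0^{-\gamma/2}M$ on $Q_j$, for a function $w$ with $\frac12\le w\le\ell_0$.
\end{lem}

\begin{proof}
Let $F_i=F+(K_i-K_k)u$, so that $(T_i+V_\omega-z)u=F_i+g$. Let $a_i=\|\cN_iu\|_{j,\ell_{i+1}}$. For $i<k$, Lemmas \ref{lem:iter} and \ref{lem:kernels} give
\begin{align*}
a_i&\le2\ell_i^{2s-\gamma}\|F_{i+1}\|_{j,\ell_{i+1}}+M+C\exp(-\tfrac12\ell_{i+1}^{\kappa/2})\|u\|_{j,4\ell_{i+1}},\\
\|F_i-F_{i+1}\|_{j,\ell_{i+1}}&\le C\ell_i^{-2s}a_i .
\end{align*}
We bound $\|u\|_{j,4\ell_{i+1}}$ by $\|u\|_\infty$ if $i=k-1$, and by $e^{m_{i+1}}a_{i+1}$ otherwise. Downward induction yields $\|F_i\|_{j,\ell_i}\le2M$ and $a_i\le6\ell_i^{2s-\gamma}M$. Hence $\|F_0-F(j)\|_{j,\ell_0}\le C\ell_0^{-\gamma}M$ and $\|u\|_{j,\ell_1}\le e^{2m_0}M$. With $G^0$ from Lemma \ref{lem:init} at level $0$,
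\[
u=G^0\big(F_0+g+(V^0-V_\omega+z-E)u\big).
\]
The claim follows with $w=G^01$.
\end{proof}

\subsection{Comparison with a periodic problem}

Fix $k\ge1$ and omit the index. For $x\in\Z^n$ let $\Lambda_x$ be a cube made of cells and centred within $\sqrt n$ of $x$. Its side is an even integer $\cL_k$ between $b/(4\sqrt n)$ and $b/(2\sqrt n)$. Let $\Lambda_x(t)$ be the concentric cube of side $t\cL_k$, and let $f^\sharp$ be the periodic extension of $f|_{\Lambda_x}$. For $|z|\le1$ and $|\theta|\le\eta$ consider
\[
\cG=\cG^x_{z,\theta}=(T+V_\omega^\sharp-z-\theta\Gamma^2)^{-1}
\]
on periodic functions. We call $\cG$ \emph{local} if $\|\cG\|_{2\to2}\le e^{3m}$, and $|\cG g|\le e^{-m^2}\|g\|_\infty$ on $\Lambda_x(\frac14)$ whenever $g=0$ on $\Lambda_x(\frac12)$.

\begin{lem}\label{lem:local}
\emph{(a)} Suppose that the periodic configuration is $m^2$-sparse at level $k-1$ and energy $E$. If $|z-E|\le e^{-m/2}$ and $\|\cG\|_{2\to2}\le e^{3m}$, then $\cG$ is local, even with $e^{-m^3}$ in place of $e^{-m^2}$.

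\emph{(b)} Let $\cG$ be local, and let $(T+V_\omega-z-\theta\Gamma^2)u=\Gamma f+g$ on $\Lambda_x$. Put $\tilde u=\cG(\Gamma f^\sharp+g^\sharp)$. Then, on $\Lambda_x(\frac18)$,
\[
|u-\tilde u|+|\Gamma(u-\tilde u)|\le e^{-m^2/2}\big(\|u\|_{x,b}+\|Tu\|_{x,b}+\|f\|_{x,b}+\|g\|_{x,b}\big).
\]
Moreover
\begin{equation}\label{eq:sup}
\|\cN\tilde u\|_\infty\le C\ell^{-n/2}\|A\tilde u\|_2+Ce^{-m}(\|f^\sharp\|_\infty+\|g^\sharp\|_\infty).
\end{equation}
\end{lem}

\begin{proof}
Call a term small if it is $O(\exp(-\ell^{\kappa/5}))$ times the norms of the data.

(a) Choose $t\in(\frac14,\frac12)$ such that $\partial\Lambda_x(t)$ has distance at least $d=\ell^{1+\kappa/2}$ from the bad points, from $\Lambda_x(\frac14)$ and from the support of $g$. By Lemma \ref{lem:iter}, $u=\cG g$ is small within distance $d/2$ of $\partial\Lambda_x(t)$. Let $\zeta=1^\sharp_{\Lambda_x(t)}$ and $u'=S(\zeta(T+1)u)$. By Lemma \ref{lem:kernels}, both $u'-\zeta u$ and $\cG^{-1}u'$ are small. Hence $u'$ is small, and so is $\zeta u$.

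(b) The function $u'=S((T+1)u)^\sharp$ differs from $u$ by a small term on $\Lambda_x(\frac34)$. Therefore $\cG^{-1}(u'-\tilde u)$ is bounded by the data, and it is small on $\Lambda_x(\frac12)$. Locality gives the first claim. The bound \eqref{eq:sup} follows from Bernstein's inequality and Lemma \ref{lem:kernels}(d).
\end{proof}

\section{A Carleman Inequality}\label{sec:carl}

We need propagation of smallness with only a logarithmic loss in the exponent. For exact solutions and $s>1/4$, an estimate of this kind is contained in \cite[Corollary 5.5]{RW}. We give a direct proof for all $s$. The subtraction of a Taylor polynomial below is used in the same way in \cite{Pr}.

Fix $\tau_0$ with $\tau_0\notin\Z$ and $\tau_0-2s\notin\Z$. Let $\|\cdot\|_*$ be the norm of $L^2(|x|^{-n}dx)$.

\begin{lem}\label{lem:carl}
Let $\tau\in\tau_0+\Z$ be large. Let $v\in L^\infty$ vanish near $0$, and let $f=\Ds v\in L^2+L^\infty$. If $P_\tau$ is the sum of the Taylor terms of $f$ at $0$ of degree less than $\tau-2s$, then
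\[
\tau^s\||x|^{-\tau}v\|_*\le C\||x|^{2s-\tau}(f-P_\tau)\|_* .
\]
\end{lem}

\begin{proof}
By approximation we may take $v\in C_c^\infty(\R^n\setminus\{0\})$. Let $v_l(r)$ and $f_l(r)$ be the coefficients of a spherical harmonic of degree $l$. The formula for the Fourier transform of homogeneous functions \cite[Chapter IV]{SW} gives, for $-n<\operatorname{Re}z<2s$,
\[
\int_0^\infty f_l\,r^{2s-z}\frac{dr}r=4^s\,\frac{\Gamma(\frac{l-z}2+s)\,\Gamma(\frac{n+l+z}2)}{\Gamma(\frac{l-z}2)\,\Gamma(\frac{n+l+z}2-s)}\int_0^\infty v_l\,r^{-z}\frac{dr}r .
\]
Here $\Gamma$ is Euler's function. On $\operatorname{Re}z=\tau$, the meromorphic continuation of the left side is the same integral with $f-P_\tau$ in place of $f$. By Stirling's formula and the reflection formula, $|\Gamma(w+s)/\Gamma(w)|\ge c(1+|w|)^s$ at a fixed distance from the poles of $\Gamma$. So the multiplier has modulus at least $c\tau^s$ on this line. Plancherel's theorem concludes the proof.
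\end{proof}

\begin{prop}\label{prop:small}
Fix $r_0>0$. Let $R$ be large and $0<\sigma\le e^{-R^3}$. Suppose that $|u|\le1$ and $|\Ds u|\le2|u|+\sigma$ in $\R^n$. If $\|u\|_{L^2(B(0,r_0))}\le\sigma$, then $\|u\|_{L^2(B(0,R))}\le\sigma^{c/\log R}$.
\end{prop}

\begin{proof}
Take $\zeta\in C_c^\infty(B(0,r_0))$ equal to $1$ near $0$. The commutator $[\Ds,\zeta]u$ is bounded in $H^1$, since $u$ is bounded and lies in $H^{2s}_{\rm loc}$. It is also $O(\sigma)$ in $H^{-2}$. By interpolation, $\|\Ds(\zeta u)\|_{L^2}\le C\sigma^{1/3}$.

Let $v=(1-\zeta)u$ and $f=\Ds v$. Near $0$ the function $f$ extends to a bounded holomorphic function, and it is $O(\sigma^{1/3})$ in $L^2$ of a real ball. By the two constants theorem, $|f|\le C\sigma^c$ on a smaller complex ball. Cauchy's estimates and Lemma \ref{lem:carl} give
\[
\tau^s\||x|^{-\tau}v\|_*\le C^\tau\sigma^c+C\||x|^{2s-\tau}v\|_* .
\]
For $\tau\ge CR^2$ we absorb the part of the last term where $|x|\le2R$. Hence
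\[
\|v\|_{L^2(B(0,R))}\le R^{n/2}\big((CR)^\tau\sigma^c+CR^22^{-\tau}\big).
\]
Choose $\tau$ close to $c'\log(1/\sigma)/\log R$, with $c'$ small.
\end{proof}

\section{Lower Bounds for Approximate Solutions}\label{sec:lower}

In this section and the next, $\bk$ is large and $(P_i)$ holds at the energy $E$ for all $i<\bk$. We write $L=\ell_\bk$ and $m=m_\bk$. Constants may now depend on all the parameters, including $\ell_0$, but not on $E$ or $\bk$. An event has \emph{overwhelming probability} if it fails with probability $O(L^{-P})$ for every $P$.

\begin{prop}\label{prop:lower}
Let $\omega$ be a random periodic configuration of period $\cL\in[\ell_\bk,\ell_{\bk+1}]$. With overwhelming probability, every real periodic $u$ with $\|u\|_\infty=1$ and $\|(H_\omega-E)u\|_\infty\le e^{-m/5}$ satisfies $\|u\|_{L^2(B(x,1))}\ge e^{-m/5}$ for all $x$.
\end{prop}

Put $h_-=m^{1-\epsilon/2}$ and $h_+=m^{1-\epsilon/4}$, so that $h_-\gg m_{\bk-1}$. Choose $k_2$ with $R:=\ell_{k_2+1}\in[m^{1/5},m^{1/4}]$. For a ball $S=B(x,R/2)$, let $\cR$ be the set of $(k_2-1)$-regular sites in $S$. Let $\mathcal I(\omega,E')$ be the number of periodic eigenvalues of $H_\omega$ below $E'$.

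\subsection{Few eigenvalues cross the energy}

\begin{lem}\label{lem:index}
There is $D=L^{o(1)}$ such that, for each $S$, the following holds with overwhelming probability. The number $\mathcal I(\omega',E')$ varies by at most $D$ when $\omega'$ runs through the fibre of $\omega$ and $|E'-E|\le e^{-h_-}$.
\end{lem}

\begin{proof}
We remove all relevant bad points by changing $L^{o(1)}$ couplings. Let $k_1$ be the first index with $m_{k_1}\ge(\log L)^{1/2}$, and let $J=\lceil\log^2L\rceil$. Then $J\le2\ell_{k_1}^{4\nu}$. By \eqref{eq:sparse} we may assume that $\omega$ is $J$-sparse at all levels $k_1\le i<\bk$.

\emph{Step 1: The points to be repaired.} Let $X_\bk$ be the whole torus. Given $X_{i+1}$, put $Y_i=X_{i+1}\cup\{x\}$ if $i\ge k_2$, and $Y_i=X_{i+1}$ otherwise. Let $X_i$ be the set of $i$-bad points that can be reached from $Y_i$ through $i$-bad points, in steps of length at most $3b_{i+1}$. By sparseness such a chain has diameter at most $CJb_{i+1}$. Hence $X_{k_1}$ is covered by $(2J)^{\bk}=L^{o(1)}$ balls of radius $10b$, where $b=b_{k_1}$.

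\emph{Step 2: The repair.} Call $B(y,t)$ repairable if the couplings in it can be changed so that all points of $B(y,t+2b)$ become $k_1$-good. This event depends only on the couplings in the shell $t<|j-y|\le t+4b$. For $t\le\ell_{k_1+2}$ it has probability at least $1/2$, by $(P_{k_1})$. So, with overwhelming probability, one of the $J$ radii $t,t+5b,\dots$ is repairable for all integer centres $y$ and all integers $t\le\ell_{k_1+1}$.

Enlarge the balls covering $X_{k_1}$ by $10Jb$. Repeatedly replace two intersecting balls by one that contains both and whose radius is at most the sum of their radii. By sparseness this ends with disjoint balls of radius at most $CJ^2b$. In each of them choose a repairable radius in the outer collar, and repair. We obtain a configuration $\tilde\omega$ that differs from $\omega$ on a set $Z$ of $L^{o(1)}$ sites.

We claim that, for $k_1\le i<\bk$, every $i$-bad point of $\tilde\omega$ is an $i$-bad point of $\omega$ outside $X_i$. For $i=k_1$ this holds by construction. The set $Z$ lies within $CJ^2b$ of $X_{k_1}$, and within $CJ^2b_i$ of $Y_{i-1}$ for $i>k_1$. Therefore the claim for $i$ implies that
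\begin{equation}\label{eq:repair}
\tilde\omega\text{ has no $i$-bad point within }2b_{i+1}\text{ of }Z,\text{ and none within }3b_{i+1}\text{ of }Y_i .
\end{equation}
By Lemma \ref{lem:iter}, the points of $X_{i+1}$ and the points within $b_{i+1}+\sqrt n$ of $Z$ are then $(i+1)$-good for $\tilde\omega$. All other points are unaffected. This proves the claim.

Consequently all points are $(\bk-1)$-good for $\tilde\omega$. The sites of $\cR$ have distance at least $b_{k_1+1}$ from $Z$, and they are $(\bk-1)$-regular for $\tilde\omega$.

\emph{Step 3: Conclusion.} Give the sites of $\cR$ arbitrary couplings in $[0,1]$. Call the resulting configurations $\omega'$ and $\tilde\omega'$. By Lemma \ref{lem:free}, $\tilde\omega'$ has the same good points as $\tilde\omega$. Divide the cells of $Z$ into cubes of side about $e^{-6m_{k_1}/s}$. Let $\Pi$ be the orthogonal projection onto the span of their indicator functions, which has rank $L^{o(1)}$. Put
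\[
U=V_{\tilde\omega'}-E'+(1-\Pi)(V_\omega-V_{\tilde\omega})(1-\Pi).
\]
This operator is admissible in Definition \ref{def:good} at level $k_1$ everywhere, and at the higher levels away from $Z$. Near $Z$ we use \eqref{eq:repair} and Lemma \ref{lem:iter}. By induction, each point that is $i$-good for $\tilde\omega$ is $i$-good for $U$, for $k_1\le i<\bk$.

So all points are $(\bk-1)$-good for $U$. If $u$ is periodic and $(\Ds+U)u=0$, then \eqref{eq:good} with $f=K_{\bk-1}u$ gives $u=0$. Thus the number of negative eigenvalues of $\Ds+U$ does not depend on $\omega'$ or $E'$. This operator differs from $H_{\omega'}-E'$ by an operator of rank $L^{o(1)}$.
\end{proof}

Call a fibre \emph{tame} if the conclusion of Lemma \ref{lem:index} holds and $|\cR|\ge cR^n$. Fibres are tame with overwhelming probability. For $h\geq h_-$, let $\mathcal A(S,h)$ be the event that the fibre is tame and that some real periodic $u$ satisfies
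\[
\|u\|_2\le1,\qquad\|(H_\omega-E)u\|_2\le e^{-20Dh},\qquad\int\varphi_ju^2\ge e^{-h}\quad\text{for all }j\in S\cap\Z^n .
\]

\begin{lem}\label{lem:sperner}
Conditionally on the couplings outside $S$, the event $\mathcal A(S,h)$ has probability at most $R^{-1/3}$.
\end{lem}

\begin{proof}
Let $\omega\in\mathcal A(S,h)$. At most $D$ eigenvalues $E'$ lie within $e^{-5h}$ of $E$. So there is $t=e^{-10ih}$, with $1\le i\le D+1$, such that no eigenvalue has $|E'-E|\in(te^{-5h},te^{5h})$. Let $\Pi$ be the spectral projection onto $|E'-E|\le te^{-5h}$. Then $\|(1-\Pi)u\|_2\le e^{-5h}$, and hence $\|\Pi\varphi_ju\|_2\ge e^{-h}/2$. Therefore
\[
\pm\big\langle\varphi_ju,(H_\omega-E\pm t)^{-1}\varphi_ju\big\rangle\ge\frac{e^{-2h}}{8t}-\frac{2e^{-5h}}t>1 .
\]
By the Birman--Schwinger principle, lowering $\omega_j$ by $1$ moves an eigenvalue across $E-t$, and raising it by $1$ moves one across $E+t$. So flipping any $j\in\cR$ changes the integer $g_t=\mathcal I(\cdot,E-t)+\mathcal I(\cdot,E+t)$.

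On a tame fibre $g_t$ is monotone and has oscillation at most $2D$. The expected number of flips that change it is thus at most
\[
C\Big|\operatorname{Cov}\Big(g_t,\sum_{j\in\cR}\omega_j\Big)\Big|\le CD|\cR|^{1/2}.
\]
Summing over $t$, the probability on the fibre is at most $CD^2|\cR|^{-1/2}\le R^{-1/3}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}

We apply Lemma \ref{lem:sperner} in many balls on which $u$ has very different sizes. The main point is to take these balls from a small family. Fix a large integer $N_0$, and suppose that $u$ violates the conclusion.

\emph{Step 1: Choice of the balls.} Let $h(x)$ be $-\log\|u\|_{L^2(B(x,R))}$, truncated to $[h_-,h_+]$. By Proposition \ref{prop:small},
\begin{equation}\label{eq:lip}
|\log h(x)-\log h(x')|\le2\log\log L\qquad\text{if }|x-x'|\le R .
\end{equation}
There is an integer point with $h=h_-$, near a maximum of $|u|$. By Proposition \ref{prop:small} there is also one with $h=h_+$. Divide the segment between them into $W=\lfloor R^{1/6}\rfloor$ equal pieces, divide each piece in the same way, and so on. After boundedly many generations the pieces are shorter than $R$.

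Suppose that $\log h$ changes by at least $X$ along a segment. Then either it changes by at least $X/(4N_0)$ along one of its pieces, or $N_0$ of the division points have intermediate values that are $X/(4N_0)$-separated. We start with $X=\frac\epsilon4\log m$. By \eqref{eq:lip} the first alternative cannot persist.

So one of the segments has division points $x_1,\dots,x_{N_0}$, and there are dyadic numbers $h_a\in[h_-/2,h_+]$, such that
\[
e^{-2h_a}\le\|u\|_{L^2(B(x_a,R))}\le e^{-h_a},\qquad h_{a+1}\ge L^{c_1}h_a .
\]
Here $c_1=c_1(N_0)>0$. The balls $S_a=B(x_a,R/2)$ are disjoint by \eqref{eq:lip}. The number of possible data $(x_a,h_a)_a$ is at most $L^{3n+3}(2W\log L)^{N_0}$.

\emph{Step 2: The probability.} Fix such data. By Proposition \ref{prop:small}, $\int\varphi_ju^2\ge\exp(-Ch_a\log L)$ for $j\in S_a$. Let $\omega'$ be an independent copy of $\omega$. Let $\omega^a$ equal $\omega'$ on $S_{a+1}\cup\dots\cup S_{N_0}$, and $\omega$ elsewhere. Then
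\[
\|(H_{\omega^a}-E)u\|_2\le\cL^{n/2}e^{-m/5}+\sum_{a'>a}e^{-h_{a'}} .
\]
Recall that $D=L^{o(1)}$. The function $\cL^{-n/2}u$ thus shows that $\omega^a\in\mathcal A(S_a,h_a\log^2L)$ for all $a$, unless one of the fibres is not tame.

The configurations $\omega^1,\dots,\omega^{a-1}$ do not depend on $\omega|_{S_a}$. Integrate over $\omega|_{S_{N_0}},\dots,\omega|_{S_1}$ in this order and use Lemma \ref{lem:sperner}. The joint event has probability at most $R^{-N_0/3}$. After summing over the data we obtain $L^{3n+3}R^{-N_0/7}$, plus a term that is $O(L^{-P})$ for all $P$. As $N_0$ is arbitrary, the proof is complete. \qed

\section{A Wegner Estimate}\label{sec:wegner}

In this section $\omega$ is a random periodic configuration of period $\cL_\bk$. We write $\Gamma,A,\eta$ for the objects of level $\bk$, and $\mathcal H=T_\bk+V_\omega-E$.

\begin{prop}\label{prop:wegner}
With probability at least $1-L^{-s}$, the operator $\mathcal H$ is invertible and $\|A\mathcal H^{-1}A\|_{2\to2}\le1/\eta$.
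\end{prop}

Put $\lambda=L^{-2p\beta}=L^{-\delta/5}$. A term is \emph{negligible} if it is $O(\exp(-m^{6/5}))$. By \eqref{eq:sparse} there is a constant $J=J(n,s,\gamma)$ such that $\omega$ is $J$-sparse at all levels with $L^{\delta/2}\le\ell_i<L$, except with probability $L^{-2p}$. We call such $\omega$ \emph{sparse}.

\subsection{Following a resonance to smaller scales}

Let $\langle f,g\rangle$ be the integral of $fg$ over a period, without conjugation. For $L^\delta\le\ell_i\le L$, let $e_{i,y}$ be the periodization of $\ell_i^{\gamma-2s}\Gamma_i(\cdot-y)$. We consider periodic solutions of
\begin{equation}\label{eq:res}
(\mathcal H-\theta A^2)u=h,\qquad\theta\in\mathbb C,\quad|\theta|\le\eta,\quad\|u\|_\infty\le e^{2m},
\end{equation}
where $h=0$ or $h=e_{i_1,y_1}\pm e_{i_2,y_2}$. Note that $\|h\|_\infty\le L^{-\delta}$.

Let $h_i$ be the sum of those terms of $h$ whose level is at least $i$. Put
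\[
\sK_i=K_i-K_\bk+\theta\Gamma^2,\qquad F_i=\sK_iu+h_i,\qquad q_i(y)=|\langle e_{i,y},u\rangle|=\ell_i^{\gamma-2s}|\Gamma_iu(y)| .
\]
Then $F_i$ is $\ell_i$-smooth, and $(T_i+V_\omega-E-\theta e^{-m})u=F_i+(h-h_i)$. Telescoping gives, for any bounded $v$,
\begin{equation}\label{eq:tele}
\|\sK_iv\|_{y,\ell_{i+1}}\le CL^{n\kappa}\max_{i\le i'\le\bk}\ell_{i'}^{\gamma-2s}\|\Gamma_{i'}v\|_{y,\ell_{i'+1}} .
\end{equation}
Let $\Sigma_i$ consist of the $(i-1)$-bad points and of $y_1,y_2$. By Lemma \ref{lem:iter}, up to a negligible term,
\begin{equation}\label{eq:off}
|\Gamma_iu(x)|\le C\ell_{i-1}^{2s-\gamma}\|F_i\|_{x,\ell_i}\qquad\text{if }\dist(x,\Sigma_i)\ge m^3\ell_i .
\end{equation}
Call $(i,y)$ \emph{dominant} if $q_i(y)\ge\lambda/2$ and $\|q_{i'}\|_{y,\ell_{i'+1}}\le2q_i(y)$ for $i\le i'\le\bk$.

\begin{lem}\label{lem:descent}
Let $\omega$ be sparse.
\begin{itemize}
\item[(a)] If $q_i(y)\ge\lambda/2$, then there is a dominant pair $(i',y')$ with $i'\ge i$, $q_{i'}(y')\ge q_i(y)$ and $|y'-y|\le m^3\ell_{i'+1}$.
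\item[(b)] Let $(i,y)$ be dominant, $k\le i$ and $\ell_k\ge L^\delta$. Then there is a dominant pair $(k,y')$ with $|y'-y|\le2m^3\ell_i$ and $q_k(y')\ge L^{-2\gamma}(\ell_i/\ell_k)^pq_i(y)$.
\end{itemize}
\end{lem}

\begin{proof}
(a) If $(i,y)$ is not dominant, pass to a pair with $i'\ge i$ and
\[
q_{i'}(y')>2\exp\big(\sqrt{|y'-y|/\ell_{i'+1}}\big)\,q_i(y).
\]
The total growth is at most $e^{3m}$. So the process stops, within the stated distance.

(b) First let $k=i-1$, and put $a=\|\Gamma_ku\|_{y,\ell_i}$. By \eqref{eq:tele},
\[
\|F_k\|_{y,\ell_i}\le CL^{n\kappa}q_i(y)+C\ell_k^{-2s}a .
\]
In $\Gamma_iu=\Gamma_i\Gamma_ku$ we use \eqref{eq:off} at level $k$. Within $B(y,m^3\ell_i)$ it applies outside a set of measure $C(m^3\ell_k)^n$. Up to a negligible term,
\[
|\Gamma_iu(y)|\le CL^{n\kappa}(\ell_k/\ell_i)^{2s-\gamma}|\Gamma_iu(y)|+C\ell_k^{-\gamma}a+C(m^3\ell_k/\ell_i)^na .
\]
Hence $a\ge m^{-4n}(\ell_i/\ell_k)^n|\Gamma_iu(y)|$. The supremum defining $a$ is attained at some $y'\in B(y,m^3\ell_i)$. There
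\[
q_k(y')\ge m^{-4n}(\ell_i/\ell_k)^{p-\gamma}q_i(y)\ge8q_i(y),\qquad\|q_k\|_{y',\ell_i}=q_k(y') .
\]
So $(k,y')$ is dominant. We now iterate. The number of steps is bounded in terms of $\delta$ and $\epsilon$, so the powers of $m$ cost less than $L^\gamma$.
\end{proof}

The point $y'$ typically lies near a bad point, where no coupling is free. The next two lemmas show that the resonance can also be seen away from the bad points.

\begin{lem}\label{lem:multipole}
Let $\sigma$ be supported in $B(0,\rho)$, with $\|\sigma\|_{L^1}\le e^{3m}$. Put $\Psi=|\cdot|^{-p}*\sigma$ and
\[
\mathsf q=\sup_{2\rho\le|x|\le m^3\rho}|x|^p|\Psi(x)|+\exp(-m^{5/4}).
\]
Then $|\Psi(x)|\le C\mathsf q|x|^{-p}$ for all $|x|\ge2\rho$, and $|\hat\sigma(\xi)|\le C\mathsf q$ for $|\xi|\le(m^3\rho)^{-1}$.
\end{lem}

\begin{proof}
For $|e|=1$, the function $t^{-p}\Psi(e/t)=\int|e-ty|^{-p}\sigma(y)\,dy$ is holomorphic and bounded by $Ce^{3m}$ for $|t|\le3/(4\rho)$. Let $P_e$ be its Taylor polynomial of degree $d=\lfloor m^{4/3}\rfloor$. On $[0,1/(2\rho)]$ the remainder is at most $\exp(-m^{5/4})$. On this interval Markov's inequality gives $\sup|P_e'|\le4\rho d^2\sup|P_e|$. Since $d^2\ll m^3$, it follows that $\sup|P_e|\le C\mathsf q$. This is the first claim.

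Iterating Markov's inequality, we get $|P_e^{(l)}(0)|\le C\mathsf q(4\rho d^2)^l$. For $l\le d$ this derivative is the value of $\Theta_l(-\partial)|x|^{-p}$ at $e$, where $\Theta_l(\xi)=\int(y\cdot\xi)^l\sigma(y)\,dy$. For a homogeneous harmonic polynomial $Y$ of degree $i$,
\[
Y(\partial)|x|^{-a}=(-1)^ia(a+2)\cdots(a+2i-2)\,Y(x)|x|^{-a-2i},\qquad\Delta|x|^{-a}=a(a+2-n)|x|^{-a-2}.
\]
For $a\ge p$ all these factors have modulus at least $1$. Expand $\Theta_l$ in spherical harmonics. We see that its $L^2$ norm on the unit sphere is at most that of $\Theta_l(\partial)|x|^{-p}$. Thus $|\Theta_l(\xi)|\le C\mathsf q(C\rho d^2|\xi|)^l$ for $l\le d$. Finally $|\hat\sigma(\xi)|\le\sum_l|\Theta_l(\xi)|/l!$, and the terms with $l>d$ add up to at most $e^{3m}m^{-3d}$.
\end{proof}

\begin{lem}\label{lem:screen}
Let $\omega$ be sparse, let $(i,y)$ be dominant, and let $k<i$ with $L^\delta\le\ell_k\le L^{1-\beta}$. There is $z\in c_0\ell_k\Z^n$ with $|z-y|\le4m^3\ell_i$, $\dist(z,\Sigma_k)\ge10b_k$ and
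\[
|F_k(z)|\ge L^{-4\gamma}(\ell_i/\ell_k)^pq_i(y),\qquad\|F_k\|_{z,\ell_k}\le3|F_k(z)| .
\]
\end{lem}

\begin{proof}
Take the dominant pair $(k+1,y')$ from Lemma \ref{lem:descent}(b). Write $\ell=\ell_k$, $v=\Gamma_ku$ and $\|\cdot\|=\|\cdot\|_{y',\ell_{k+1}}$. Points outside $B(y',m^3\ell_{k+1})$ contribute negligibly to these norms.

\emph{Step 1: Isolating the bad points.} Cover $\Sigma_k\cap B(y',\ell_{k+2})$ by at most $J+2$ balls $B(x_a,\rho/2)$, starting with $\rho=mb_k$. While two centres are closer than $m^{20}\rho$, delete one of them and multiply $\rho$ by $m^{21}$. At the end $m^{20}\rho\le\ell_{k+1}$, because $\nu$ is small.

Let $\Omega_t$ be the complement of $\bigcup_aB(x_a,t\rho)$. Put $r=m^{10}\rho$ and
\[
F^*=\sK_ku-(K_\ell-K_r)v,\qquad X=\|F^*\|,\qquad M=\|1_{\Omega_{3/4}}F_k\|+L^{-\delta}.
\]
The function $F^*$ is $r$-smooth. By \eqref{eq:off} and the definitions,
\begin{equation}\label{eq:out}
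\|1_{\Omega_1}v\|\le\ell^{2s}M,\qquad\|1_{\Omega_1}(K_\ell-K_r)v\|\le M+X .
\end{equation}

\emph{Step 2: The field of one ball.} Apply Lemma \ref{lem:multipole}, centred at $x_a$, to $\sigma_a=1_{B(x_a,\rho)}v$. Let $w_a$ be the weight of $\|\cdot\|$ at $x_a$. Within distance $m^{20}\rho/2$ of $x_a$ the weight is comparable to $w_a$. In this region the other balls contribute negligibly to $(K_\ell-K_r)v$ and to $\Gamma_rv$. By \eqref{eq:out},
\[
w_a|(K_\ell-K_r)\sigma_a(x)|\le C(M+X)\qquad\text{for }2\rho\le|x-x_a|\le m^3\rho .
\]
Outside $B(x_a,2\rho)$ we have $K_\ell\sigma_a=c_{n,s}\Psi$ up to a negligible term. The bound for $\hat\sigma_a$ gives $|K_r\sigma_a|\le C\mathsf q_ar^{-p}$, and this can be absorbed. Therefore
\begin{equation}\label{eq:charge}
w_a\mathsf q_a\le C(m^3\rho)^p(M+X).
\end{equation}

\emph{Step 3: Conclusion.} By \eqref{eq:out}, \eqref{eq:charge} and Lemma \ref{lem:multipole},
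\[
\|1_{\Omega_{m^5}}F^*\|\le CM+Cm^{-2p}(M+X).
\]
Every point is within $m^{-5}r$ of $\Omega_{m^5}$. As $F^*$ is $r$-smooth, this gives $X\le CM$. Hence
\[
\|\Gamma_rv\|\le C\ell^{2s}M+Cr^{-n}(m^3\rho)^pM\le Cr^{2s}M .
\]
Since $\Gamma_{k+1}u=\Gamma_{k+1}\Gamma_rv$, we obtain $q_{k+1}(y')\le L^\gamma M$. Also $L^{-\delta}\ll L^{-\gamma}\lambda$. So there is $x\in\Omega_{3/4}\cap B(y',m^3\ell_{k+1})$ with $|F_k(x)|\ge\frac12L^{-\gamma}q_{k+1}(y')$.

As in Lemma \ref{lem:descent}(a), we move $x$ by at most $m^3\ell$, increasing $|F_k(x)|$, until $\|F_k\|_{x,\ell}\le2|F_k(x)|$. Then we pass to a nearest grid point and use \eqref{eq:bern}.
\end{proof}

\subsection{Resampling}

Let $G=(\mathcal H-i\eta A^2)^{-1}$. This operator is symmetric for $\langle\cdot,\cdot\rangle$, and $\|G\|_{2\to2}\le e^m/\eta$ for every $\omega$. So $u=Gh$ satisfies \eqref{eq:res} with $\theta=i\eta$. Define
\[
\pi(r)=\sup\big\{\PP(|\langle h,Gh\rangle|\ge\lambda):\ h=e_{i_1,y_1}\pm e_{i_2,y_2},\ \ell_{i_1},\ell_{i_2}\ge r\big\},\qquad N=\lfloor\lambda^{-2}L^{-6\gamma}\rfloor .
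\]

\begin{lem}\label{lem:resample}
Fix $k$ with $L^\delta\le\ell_k<L$. Fix $h$ as above with $i_1,i_2\ge k$, and a point $z$ at distance at least $10b_k$ from $y_1$ and $y_2$. Put $u=Gh$, $\mu=\langle h,u\rangle$ and $F=F_k$. Let $\cE$ be the event that $B(z,c_0\ell_k)$ contains at least $N$ sites that are $(k-1)$-regular, and that
\[
|\mu|\ge\lambda,\qquad|F(z)|\ge L^\gamma\lambda^{-1/2}|\mu|,\qquad\|F\|_{z,\ell_k}\le3|F(z)| .
\]
Then $\PP(\cE)\le\lambda L^{6\gamma}\pi(\ell_k)+L^{-3p}$.
\end{lem}

\begin{proof}
Let $\cR$ consist of the first $N$ of these sites. We work on one fibre. By Sperner's lemma, in the form of the LYM inequality, an antichain in the fibre has probability at most $CN^{-1/2}$.

\emph{Step 1: $\cE$ is an antichain.} Call a configuration \emph{coherent} if $|F(z)|\ge\lambda$ and $\|F\|_{z,\ell_k}\le4|F(z)|$. By Lemma \ref{lem:profile} and \eqref{eq:bern}, $u/F(z)$ then has modulus at least $1/4$ and argument in $[-\pi/6,\pi/6]$ on the cells of $\cR$. For coherent $\omega<\omega'$ the resolvent identity gives
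\begin{equation}\label{eq:green}
|\mu-\mu'|=|\langle u,(V_{\omega'}-V_\omega)u'\rangle|\ge c|F(z)F'(z)| .
\end{equation}
If both belong to $\cE$, the right side is at least $cL^{2\gamma}\max(|\mu|,|\mu'|)$, which is impossible.

\emph{Step 2: The effect of one flip.} Let $\mathcal C$ be the set of all $e_{i,y}$ with $i\ge k$ and $y\in c_0\ell_i\Z^n\cap B(z,m^3\ell_{i+1})$. It has at most $L^\gamma$ elements. Let $v$ be periodic with $\|v\|_\infty\le e^{3m}$. By \eqref{eq:tele} and \eqref{eq:bern}, up to a negligible term,
\begin{equation}\label{eq:net}
\|\sK_kv\|_{z,\ell_k}\le CL^{n\kappa}\max_{e\in\mathcal C}|\langle e,v\rangle| .
\end{equation}
Put $\Phi=L^{-\delta}+\max_{e,e'\in\mathcal C}|\langle e,Ge'\rangle|$. On the cells of $\cR$, Lemma \ref{lem:profile} gives $|Ge|\le CL^{n\kappa}\Phi$ for $e\in\mathcal C$. Up to a negligible term it also gives $|u|\le C\|F\|_{z,\ell_k}$ there.

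Let $\omega$ and $\omega'$ differ at one site. The resolvent identity and \eqref{eq:net} yield
\begin{equation}\label{eq:flip}
\Big|\frac1\Phi-\frac1{\Phi'}\Big|\le L^\gamma,\qquad\|F'-F\|_{z,\ell_k}\le L^\gamma\Phi'\big(\|F\|_{z,\ell_k}+L^{-\delta}\big).
\end{equation}

\emph{Step 3: A resonance survives.} Let $\mathcal B=\{\Phi\ge2\lambda\}\cup\{|\mu|\ge\lambda\}$. Suppose that, on the fibre, $\PP(\cE)\ge L^{-3p}$ and $\PP(\mathcal B)\le1/4$. Let $\cE'$ be the set of $\omega'\notin\mathcal B$ within Hamming distance $d=\sqrt N\log L$ of $\cE$. By McDiarmid's inequality \cite{Mc}, $\PP(\cE')\ge1/2$.

Join $\omega'\in\cE'$ to $\omega\in\cE$ by at most $d$ flips. We have $d\lambda L^\gamma\le L^{-\gamma}$. So the first bound in \eqref{eq:flip} gives $\Phi\le4\lambda$ along the path. The second then gives $\|F'-F\|_{z,\ell_k}\le CL^{-\gamma}|F(z)|$. Thus $\omega'$ is coherent, $|F'(z)|\ge\frac12L^\gamma\lambda^{1/2}$ and $|\mu'|<\lambda$. By \eqref{eq:green}, $\cE'$ is an antichain, which is a contradiction.

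Consequently $\PP(\cE)\le CN^{-1/2}\PP(\mathcal B)+L^{-3p}$ on every fibre, and hence also without conditioning. By polarization, $\PP(\mathcal B)\le CL^{2\gamma}\pi(\ell_k)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wegner}}

\emph{Step 1: A recursion for $\pi$.} Let $r\ge L^{2\delta}$, and let $h$ be as in the definition of $\pi(r)$. Suppose that $\omega$ is sparse and $|\mu|\ge\lambda$. Then $q_{i_1}(y_1)$ or $q_{i_2}(y_2)$ is at least $|\mu|/2$. Lemma \ref{lem:descent}(a) gives a dominant pair $(i,y)$ with $\ell_i\ge r$ and $q_i(y)\geq|\mu|/2$.

Let $k$ be maximal with $\ell_k\le\ell_iL^{-\beta-6\gamma}$, and take $z$ from Lemma \ref{lem:screen}. There are at most $L^{n(\beta+8\gamma)}$ possible pairs $(k,z)$. Since $z$ is far from $\Sigma_k$, the $(k-2)$-regular sites in $B(z,c_0\ell_k)$ are $(k-1)$-regular. By Lemma \ref{lem:free}(b) there are at least $N$ of them, for all pairs, with overwhelming probability. So the event $\cE$ occurs for $(k,z)$.

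In Lemma \ref{lem:resample} the assumption $i_1,i_2\geq k$ served only to bound $\PP(|\mu|\geq\lambda)$. Here that probability is at most $\pi(r)$ in any case. Since $\pi$ is nonincreasing, we obtain
\[
\pi(r)\le L^{-(2p-n)\beta+(8n+6)\gamma}\,\pi(rL^{-\beta-7\gamma})+CL^{-2p}.
\]
We iterate this from $r=L^{1/2-\delta}$ down to $L^{2\delta}$. As $\gamma$ is small in terms of $\beta$ and $\delta$,
\begin{equation}\label{eq:pi}
\pi(L^{1/2-\delta})\le L^{-(2p-n)(1/2-4\delta)} .
\end{equation}

\emph{Step 2: A resonance has a far field.} Assume that $\omega$ is sparse and that the conclusion of Proposition \ref{prop:lower} holds. If the assertion fails, then $\mathcal Hu=\theta A^2u$ for some real $u\ne0$ and $\theta\in[-\eta,\eta]$. We claim that $\|\Gamma u\|_2\ge e^{-m/2}\|u\|_2$.

Suppose not, and normalize $\|u\|_\infty=1$. Then $|\mathcal Hu|+|K_\bk u|\le e^{-m/3}$. There is a unit ball at distance at least $m^3L$ from the $(\bk-1)$-bad points. On it, Lemma \ref{lem:iter} gives $|u|\le e^{-m/4}$. This contradicts Proposition \ref{prop:lower}.

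\emph{Step 3: Conclusion.} Now normalize $\max q_\bk=1$. Then \eqref{eq:res} holds with $h=0$, and $\eta\|Au\|_2^2\le2\eta\|\Gamma u\|^2_2\le L^p$. Fix $k$ with $L^{1/2-\delta}\le\ell_k\le L^{1/2}$. By Lemma \ref{lem:descent}(b) and \eqref{eq:bern}, there is $z\in c_0\ell_k\Z^n$ with $|z|\le b_\bk$ and $q_k(z)\ge\frac12L^{p/2-2\gamma}$.

Let $e=e_{k,z}$. We have $u=(\theta-i\eta)GA^2u$ and $\im\langle e,Ge\rangle=\eta\|AGe\|_2^2$. Therefore
\[
|\langle e,Ge\rangle|\ge\frac{q_k(z)^2}{4\eta\|Au\|_2^2}\ge cL^{-4\gamma}\ge\lambda .
\]
By \eqref{eq:pi}, the probability that this happens for some $z$ is at most
\[
CL^{n(1/2+\delta+\kappa)}L^{-(2p-n)(1/2-4\delta)}\le L^{-2s+9p\delta}\le L^{-3s/2}.
\]
The events excluded in Step 2 have probability $O(L^{-2p})$. \qed

\section{Proofs of Theorems \ref{thm:loc} and \ref{thm:landis}}\label{sec:proofs}

\subsection{The induction on scales and the proof of Theorem \ref{thm:landis}}

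Fix $k_*$ so large that the preceding results apply for $\bk>k_*$. This choice does not depend on $E$. Put $2E_0=(\log\ell_{k_*})^{-2p-2}$. We show that $(P_k)$ holds for all $k$ and all $|E|\le2E_0$. For $k\le k_*$ this is Lemma \ref{lem:init}.

Let $k>k_*$, assume $(P_i)$ for $i<k$, and fix $x\in\Z^n$. We use Proposition \ref{prop:wegner}, \eqref{eq:sparse} and Lemma \ref{lem:local}(a). With probability at least $1-2\ell_k^{-s}$, the operator $\cG=\cG^x_{E,0}$ is local and $\|A\cG A\|\le1/\eta$.

Let $y\in\Lambda_x(\frac18)$, and let $U,u,f,g$ be as in Definition \ref{def:good} at $y$. Apply Lemma \ref{lem:local}(b) with $g'=g-(U-V_\omega+E)u$ in place of $g$. We have
\[
\ell^{-n/2}\|A\tilde u\|_2\le C\ell^{2s-\gamma-n\kappa/2}\big(\|f\|_{L^\infty(\Lambda_x)}+e^{m/2}\|g'\|_{L^\infty(\Lambda_x)}\big).
\]
Together with \eqref{eq:sup} and \eqref{eq:tol}, this gives \eqref{eq:good} at $y$. A ball of radius $b_k$ is covered by boundedly many cubes $\Lambda_x(\frac18)$. This proves $(P_k)$.

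Theorem \ref{thm:landis} now follows from Proposition \ref{prop:lower}, because we may take $\nu\le\nu_0$. \qed

\subsection{Proof of Theorem \ref{thm:loc}}

Take a random periodic configuration of large period $\cL$. Let $u$ run through an orthonormal basis of the periodic eigenfunctions of $H_\omega$ with eigenvalues $E_u\le E_0$. Domination by the free semigroup and interior regularity give
\begin{equation}\label{eq:heat}
\sum_u|u(y)|^2\le C,\qquad\|u\|^2_{C^s(Q_j)}\le C\int_{\R^n}\frac{|u(y)|^2}{(1+|y-j|)^{p}}\,dy .
\end{equation}

\emph{Step 1: Exceptional points.} Put $\rho_k=\ell_{k+2}$, and let $\bk$ be minimal with $\rho_\bk\ge\sqrt n\cL$. Call $y$ a \emph{$k$-peak for $x$} if
\[
e^{-\sqrt{|y-x|/\rho_k}}\,\cN_ku(y)\ge\tfrac1{10}\|\cN_ku\|_{x,\rho_k}.
\]
For a large constant $C_0$, consider the condition
\begin{equation}\label{eq:record}
\|K_ku\|_{x,\rho_k}\le C_0\,\ell_k^{-2s}\|\cN_ku\|_{x,\rho_k}.
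\end{equation}
Let $\mathcal X_k(u)$ be the set of points $x$ that satisfy \eqref{eq:record} and have a $k$-peak at distance more than $3b_k$.

By periodicity, \eqref{eq:record} holds for $k=\bk$. Suppose that it holds for $k$ and that $x\notin\mathcal X_k(u)$. Then all $k$-peaks lie within $3b_k$ of $x$, so $\|\cN_ku\|_{x,\rho_k}\le C\|\cN_{k-1}u\|_{x,\rho_{k-1}}$. Write $K_{k-1}=K_k+(K_{k-1}-K_k)$. We find that \eqref{eq:record} holds for $k-1$.

If $|x-x'|\le\rho_i$, then $x$ and $x'$ have a common $i$-peak. By downward induction, any two points outside $\bigcup_{k\le i\le\bk}\mathcal X_i(u)$ are therefore within $6b_k$ of each other.

Fix a large $k\le\bk$ and omit the index. Fix $\Lambda=\Lambda_{x_0}(\frac18)$, and put $w_u=\|u\|^2_{L^2(\Lambda)}$. In Steps 2--4 we prove
\begin{equation}\label{eq:exc}
\EE\sum_{u:\ \mathcal X_k(u)\cap\Lambda\ne\emptyset}w_u\le Cb^n\ell^{-\gamma/20}.
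\end{equation}

\emph{Step 2: Reductions.} Let
\[
w_u^+=\int_{\R^n}\Big(1+\frac{|y-x_0|}{m^3\rho}\Big)^{-p}|u|^2dy .
\]
By \eqref{eq:heat}, $\sum_uw_u^+\le C(m^3\rho)^n$. So we may discard all $u$ with $w_u^+>\ell^{\gamma/10}w_u$.

For a remaining $u$, choose $x\in\mathcal X_k(u)\cap\Lambda$ and a peak $y$ at distance more than $3b$. Put $a=\cN u(y)$. By \eqref{eq:heat} we have $|y-x|\le m^3\rho$ and
\[
ce^{-2m}b^{-n}w_u\le a^2\le C\ell^{-n}w_u^+ .
\]
By \eqref{eq:record}, at both points $x'\in\{x,y\}$,
\begin{equation}\label{eq:both}
\|\cN u\|_{x',\rho}+\ell^{2s}\|Ku\|_{x',\rho}\le Ca .
\end{equation}
We assign three data to $u$:
\begin{itemize}
\item a dyadic number $t\in[e^{-3m},\ell^{-s}]$ comparable to $\ell^{-2s}b^na^2/w_u$;
\item a point $z\in t\Z+it$ with $|z-E_u|\le2t$;
\item a centre $y_0$, from a fixed list of $\ell^{4n\epsilon}$ points, with $y\in\Lambda_{y_0}(\frac18)$.
\end{itemize}
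The cubes $\Lambda_{x_0}$ and $\Lambda_{y_0}$ are disjoint modulo the period.

We may assume that $\cG^{x_0}_{z,i\ell^{-2s}}$ and $\cG^{y_0}_{z,0}$ are local for all these data. To see this, apply \eqref{eq:sparse} with $J=m^2$ on an $e^{-m}$-net of energies in $[-2E_0,2E_0]$. Outside an event of probability $e^{-m}$, Lemma \ref{lem:local}(a) gives the bound $e^{-m^3}$ on the segment $[-2E_0,2E_0]+ie^{-3m}$. The two constants theorem then gives the bound $e^{-m^2}$ at all our points $z$.

\emph{Step 3: The cube $\Lambda_{y_0}$ is resonant at $z$.} Let $\cG=\cG^{y_0}_{z,0}$. We claim that
\begin{equation}\label{eq:resz}
\|A\cG A\|>2/\eta .
\end{equation}
Otherwise $\|A\cG\|^2=t^{-1}\|A(\im\cG)A\|\le2/(\eta t)$. Use Lemma \ref{lem:local}(b) with $f=Ku$ and $g=(E_u-z)u$. By \eqref{eq:both} and the choice of $t$,
\[
\|A\tilde u\|_2\le C\eta^{-1}\ell^{-2s}b^{n/2}a+C(tw_u^+/\eta)^{1/2}\le C\ell^{n/2-\gamma/3}a .
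\]
Then \eqref{eq:sup} gives $\cN u(y)\le a/2$, a contradiction.

For fixed $z$ and $y_0$, the event \eqref{eq:resz} has probability at most $C\ell^{-s}$. Indeed, let $\mathcal Z$ be the set of real $E'$ at which $\|A\cG^{y_0}_{E',0}A\|>1/\eta$. By Proposition \ref{prop:wegner}, its harmonic measure from $z$ has expectation at most $\ell^{-s}+Ct/E_0$. Suppose that this harmonic measure is at most $1/2$. For a unit vector $v$, the function $z\mapsto(A\cG^{y_0}_{z,0}Av,v)_{L^2}$ maps the upper half-plane to itself. By L\"owner's lemma, $[-1/\eta,1/\eta]$ has harmonic measure at least $1/2$ from its value at $z$. So this value has modulus at most $1/\eta$, and \eqref{eq:resz} fails.

\emph{Step 4: The cube $\Lambda_{x_0}$ has spectral weight near $z$.} Now let $\cG_z=\cG^{x_0}_{z,i\ell^{-2s}}$ and $W=t+\ell^{-2s}\Gamma^2$. Then $\cG_zW\cG_z^*=\im\cG_z$. Apply Lemma \ref{lem:local}(b) with $f=Ku-i\ell^{-2s}\Gamma u$ and $g=(E_u-z)u$. By \eqref{eq:both},
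\[
\tilde u=\cG_zW^{1/2}v,\qquad\|v\|_2^2\le C\ell^{-2s}b^na^2+Ctw_u^+\le C\ell^{\gamma/10}tw_u .
\]
Divide $\Lambda$ into cubes of side about $\ell^{-\gamma/s}$, and let $\Pi$ project onto the span of their indicator functions. By \eqref{eq:heat}, $\|\Pi u\|_2^2\ge\frac34w_u$. Hence $|(\tilde u,\Pi u)_{L^2}|\ge w_u/2$. The Cauchy--Schwarz inequality gives
\[
w_u\le C\ell^{\gamma/10}\,t\,(\im\cG_z\,\Pi u,\Pi u)_{L^2}.
\]
By Bessel's inequality, the sum of $w_u$ over all $u$ with given data is at most $C\ell^{\gamma/10}t\operatorname{tr}(\Pi\im\cG_z\Pi)$. This trace is independent of the event \eqref{eq:resz}.

The quadratic form of $\cG_z$ at a unit vector is the Stieltjes transform of a probability measure. Therefore $\sum_{z\in t\Z+it}t\im\cG_z\le C$. There are $O(m)$ values of $t$. So the remaining eigenfunctions contribute at most
\[
Cm\,\ell^{4n\epsilon}\,\ell^{\gamma/10}\,\ell^{-s}\operatorname{rank}\Pi\le b^n\ell^{-s/2}
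\]
to the expectation. This proves \eqref{eq:exc}.

\emph{Step 5: Conclusion.} By Step 1,
\[
\iint_{|x-x'|>6b_k}|u(x)|^2|u(x')|^2\,dx\,dx'\le2\sum_{k\le i\le\bk}\|u\|^2_{L^2(\mathcal X_i(u))}.
\]
Sum over $u$, and use \eqref{eq:exc} and translation invariance. For some $c>0$ we obtain, uniformly in $\cL$,
\begin{equation}\label{eq:corr}
\EE\sum_u\|u\|^2_{L^2(Q_0)}\|u\|^2_{L^2(|x|>r)}\le Cr^{-c}.
\end{equation}

Let $r_1=r^{c/(8n)}$. Consider the eigenfunctions with $\|u\|^2_{L^2(|x|>r_1)}\le\frac12$ and $\|u\|^2_{L^2(|x|>r)}\le r^{-c/2}$. By \eqref{eq:heat} there are at most $Cr_1^n$ of them. By \eqref{eq:corr}, all the others have expected total mass at most $Cr_1^{-c}+Cr^{-c/2}$ on $Q_0$. Hence, with a smaller $c$,
\[
\EE\sup_\phi\big\|1_{\{|x|>r\}}\phi(H_\omega)1_{Q_0}\big\|\le Cr^{-c}.
\]
The supremum is over continuous $\phi$ with $|\phi|\le1$ and compact support in $(-1,E_0)$.

Finally, take the periodic configurations to be extensions of one configuration on $\Z^n$, and let $\cL\to\infty$. By the Feynman--Kac formula, the matrix elements of $\phi(H_\omega)$ between compactly supported functions converge. By Fatou's lemma the last bound holds for the operator \eqref{eq:H}. By approximation it holds for $\phi(E)=e^{-itE}1_I(E)$, simultaneously for all $t$. The same is true for every cell in place of $Q_0$. The RAGE theorem now shows that, almost surely, there is no continuous spectrum in $I$. \qed

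\end{document}
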